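\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\UU}{\mathsf{U}}
\newcommand{\VV}{\mathsf{V}}
\newcommand{\NN}{\mathsf{N}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ka}{\kappa}
\newcommand{\ld}{\lambda}
\newcommand{\s}{\sigma}
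\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Density of smooth solutions to the cubic NLS]
{On the density of smooth solutions to the one-dimensional cubic nonlinear Schr\"odinger equation in negative Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic nonlinear Schr\"odinger equation on the circle, with either sign, and the focusing equation on the line. We prove that its smooth solutions are dense in $C([0,T];H^s)$ if and only if $s<-\frac12$. Below the scaling critical regularity, norm inflation at general initial data is thus a special case of the fact that every continuous path is a uniform limit of solutions. At the critical regularity, norm inflation is known to occur, but density fails.
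\end{abstract}

\maketitle

\section{Introduction}

We study the one-dimensional cubic nonlinear Schr\"odinger equation (NLS):
\begin{equation}\label{NLS}
i\partial_t u+\partial_x^2u=2\s|u|^2u,\qquad (x,t)\in\M\times\R,
\end{equation}
where $\M=\R$ or $\M=\T=\R/2\pi\Z$. It is defocusing for $\s=1$ and focusing for $\s=-1$. A \emph{smooth solution} is a global solution with Schwartz data on $\R$, or with $C^\infty$ data on $\T$.

The scaling $u\mapsto\ld u(\ld x,\ld^2t)$ singles out the regularity $s_{\rm crit}=-\frac12$. Above it, smooth solutions obey global a priori bounds in $H^s$ \cite{KVZ,KT}, and \eqref{NLS} is well-posed in $H^s(\R)$ \cite{HKV}. For $s\le-\frac12$, there is norm inflation at the origin \cite{CCT,Ki,OW}. Oh \cite{Oh} proved that in this range it occurs at every $u_0\in H^s(\M)$: for each $\eps>0$, some solution satisfies
\begin{equation}\label{NI}
\|u(0)-u_0\|_{H^s}<\eps\qquad\text{and}\qquad\|u(t)\|_{H^s}>\eps^{-1}
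\end{equation}
at some time $t\in(0,\eps)$. Versions with infinite loss of regularity, in which the second norm is replaced by an arbitrary Sobolev norm, were obtained in \cite{CK,Ki,BC} at the origin and in \cite{BH} at general data.

These results make one norm large at one short time, which is chosen by the construction. The strongest statement of this kind would prescribe the whole trajectory on a given time interval. We determine when this is possible.

\begin{theorem}\label{THM}
Let $\M=\T$ and $\s=\pm1$, or let $\M=\R$ and $\s=-1$. Let $T>0$.

\smallskip\noindent
\textup{(i)} Let $s<-\frac12$. For every $\gamma\in C([0,T];H^s(\M))$ and $\eps>0$, there is a smooth solution $u$ to \eqref{NLS} such that
\[
\sup_{0\le t\le T}\|u(t)-\gamma(t)\|_{H^s(\M)}<\eps .
\]

\noindent
\textup{(ii)} Let $s\ge-\frac12$. Then smooth solutions are not dense in $C([0,T];H^s(\M))$.
\end{theorem}

Taking $\gamma(t)=u_0+Rt\phi$, with $\phi\neq0$ smooth and $R$ large, we obtain a form of \eqref{NI} with infinite loss of regularity that persists in time.

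\begin{corollary}
Let $\M$, $\s$, and $s$ be as in Theorem \ref{THM}\,\textup{(i)}. Given $u_0\in H^s(\M)$, $s'\in\R$, and $0<\eps<1$, there is a smooth solution with $\|u(0)-u_0\|_{H^s}<\eps$ and $\|u(t)\|_{H^{s'}}>\eps^{-1}$ for all $t\in[\eps,\eps^{-1}]$.
\end{corollary}

The argument in \cite{Oh} expands the solution in powers of large initial data, and the expansion converges only for a very short time. To reach a fixed time $T$, we construct exact solutions by using complete integrability. On the circle, we superpose large plane waves and much faster trains of bright or dark solitons. The mass density of a train modulates the phase of a plane wave, and one side band of the modulated wave becomes a prescribed Fourier mode of $\gamma$. The superposition is a series indexed by chains of building blocks, and it converges uniformly on $[0,T]$. On the line, we use narrow two-soliton bound states whose frequencies are in the ratio $1:2$.

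For $s>-\frac12$, part (ii) follows from the known a priori bounds, so its content is the endpoint. In the focusing case, we show that a conserved spectral quantity is continuous in $H^{-1/2}$. In the defocusing case, we compare a conserved quantity with the $H^{-1/2}$-norm at typical times.

Several of our tools are classical. The gluing procedure is a version of the dressing and Baker--Akhiezer constructions \cite{ZS,Kr,SW}, carried out in the plane of the quasimomentum. The description of periodic spectra by comb domains is due to Marchenko--Ostrovskii \cite{MO}. Sums of Green functions over Dirichlet eigenvalues are used as in Sodin--Yuditskii \cite{SoY}. Conserved quantities similar to the one in Subsection \ref{SUB:def} appear in \cite{KVZ,KT,HKV,BD}.

We close the introduction with two remarks.

\begin{remark}
High-to-low interactions have also been used to construct non-unique rough solutions on $\T$; see Christ \cite{Ch} and Peng \cite{Pe}. The solutions in Theorem \ref{THM} are smooth, and hence determined by their data.
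\end{remark}

\begin{remark}
Theorem \ref{THM} does not cover the defocusing equation on $\R$. That equation has no bound states, and high frequencies leave every bounded region, so neither of our constructions applies. We do not know the threshold for density in this case.
\end{remark}

\section{Preliminary analysis}

In this section we construct the building blocks on $\T$ and show how to glue them.

\subsection{The Lax pair}

Set
\[
J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
Q=Q(u)=\begin{pmatrix}0&u\\ \s\bar u&0\end{pmatrix},\quad
\UU(z,u)=\tfrac i2zJ+Q,
\]
and $\VV=-z\UU+iJ(Q_x-Q^2)$. Then \eqref{NLS} is the compatibility condition of
\begin{equation}\label{Lax}
\psi_x=\UU\psi,\qquad\psi_t=\VV\psi .
\end{equation}
Write $f^*(z)=\overline{f(\bar z)}$. We call a scalar function \emph{real} if $f^*=f$, and a matrix function \emph{real} if it has the form $\left(\begin{smallmatrix}f&g\\ \s g^*&f^*\end{smallmatrix}\right)$. The \emph{residue} of a function holomorphic at infinity is the coefficient of $z^{-1}$ in its expansion there.

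On $\T$, a function $u$ solves the Wick ordered equation
\begin{equation}\label{WNLS}
i\partial_tu+\partial_x^2u=2\s\Big(|u|^2-2\fint|u|^2dx\Big)u
\end{equation}
if and only if $e^{-4i\s t\fint|u|^2}u$ solves \eqref{NLS}.

\begin{lemma}\label{LEM:Lax}
Let $m=I+m_1p^{-1}+\cdots$, $z=p+z_1p^{-1}+\cdots$, and $q=p^2+O(p^{-1})$ be real and holomorphic for large $|p|$. Suppose that $m$ is smooth in $(x,t)$ and $2\pi$-periodic in $x$, and that $z$ and $q$ depend only on $p$. Put $u=-i(m_1)_{12}$. If $(m_x+\frac i2pmJ)m^{-1}$ is a polynomial in $z$, then it equals $\UU(z,u)$, and
\begin{equation}\label{mass}
z_1=2\s\fint|u|^2,\qquad
\partial_x\big((m_1)_{11}-(m_1)_{22}\big)=-2i\s\Big(|u|^2-\fint|u|^2\Big).
\end{equation}
If $(m_t-\frac i2qmJ)m^{-1}$ is also a polynomial in $z$, then $u$ solves \eqref{WNLS}.
\end{lemma}

\begin{proof}
Let $\NN=mJm^{-1}$. The two polynomials are the polynomial parts in $z$ of $\frac i2p\NN$ and $-\frac i2q\NN$. The first is $\frac i2zJ+\frac i2[m_1,J]=\UU(z,u)$. The coefficient of $p^{-1}$ in $m_x+\frac i2pmJ=\UU m$ gives $\partial_x(m_1)_{11}=-\partial_x(m_1)_{22}=\frac i2z_1-i\s|u|^2$, which implies \eqref{mass}. From $\NN^2=I$ and $\NN_x=[\UU,\NN]$, we find
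\[
\NN=J-2iQz^{-1}+2J(Q^2-Q_x)z^{-2}+O(z^{-3}).
\]
Since $q=z^2-2z_1+O(z^{-1})$, the second polynomial is $\VV+iz_1J$. Its compatibility with $\UU$ is \eqref{WNLS}.
\end{proof}

\subsection{Building blocks}

\begin{definition}
A \emph{block} of radius $\rho$ consists of real scalar functions $w(\xi)$, $y(\xi)$ and a real matrix function $n(x,\xi)$, smooth and $2\pi$-periodic in $x$. They are holomorphic for $|\xi|\ge\rho$, where they satisfy
\begin{gather}
|w-\xi|\le\frac{\rho^2}{100|\xi|},\qquad|y-\xi^2|\le\frac{\rho^2}{100},\qquad|n-I|\le\frac{\rho}{100|\xi|},\label{block1}\\
n_x+\tfrac i2wnJ=\UU(\xi,U)n\label{block2}
\end{gather}
for some potential $U(x)$. For $F$ holomorphic near $|\xi|=\rho$, let $F_+$ and $F_-$ be the parts of its Laurent series with nonnegative and negative powers. Given a real function $\varphi$, holomorphic for $|\xi|\le2\rho$, a \emph{$\varphi$-evolution} of the block is a smooth family of blocks $(w,y,n(t))$ with $n(0)=n$ and
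\begin{equation}\label{block3}
\big((n_t-\tfrac i2y\varphi nJ)n^{-1}\big)_-=0 .
\end{equation}
\end{definition}

If $ynJn^{-1}$ is a polynomial, the constant family is a $\varphi$-evolution for every $\varphi$. We then call the block \emph{stationary}. Since $iU$ is an entry of the residue of $n$, induction on \eqref{block2} at $|\xi|=\rho$ and the maximum principle give
\begin{equation}\label{deriv}
|\partial_x^kn|\les_k\rho^k\qquad\text{for }|\xi|\ge\rho .
\end{equation}
The \emph{dilation} of a block by a positive integer $\ld$ is $(\ld w(\xi/\ld),\ld^2y(\xi/\ld),n(\ld x,\xi/\ld))$. It is a block of radius $\ld\rho$. Evolutions are dilated by also replacing $t$ with $\ld^2t$.

\begin{proposition}\label{PROP:block}
There is a constant $C_0$ such that the following hold for $\s=\pm1$.

\smallskip\noindent
\textup{(i)} For $B>0$, there is a stationary block of radius $C_0B$ with $U\equiv B$, such that $n$ is independent of $x$ and has unit diagonal, and $y=w^2+2\s B^2+O(B^3/|\xi|)$.

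\smallskip\noindent
\textup{(ii)} For all large $\mu$, there is a block of radius $C_0\mu$ such that
\[
|w-\xi|\les\frac{\mu}{|\xi|},\qquad y=w^2+\mathrm{const}+O\Big(\frac{\mu^2}{|\xi|}\Big),\qquad
\Big|\fint|U|^2e^{ix}dx\Big|\ges\frac{\mu}{\log^2\mu}.
\]
If $|\varphi|\le2$, it has a $\varphi$-evolution on $0\le t\le\mu$ with $|n(t)-n|\le1/|\xi|$.
\end{proposition}

\begin{proof}
We begin with a general construction. Let $\NN(x,\xi)=J+O(\xi^{-1})$ be traceless, with $i\NN$ real, $\NN^2=I$, and $\NN_x=[\UU(\xi,U),\NN]$. The matrix $n^\circ=(I+\NN J)/(1+\NN_{11})$ has unit diagonal and satisfies $\NN n^\circ=n^\circ J$. Hence $\mathsf d=(n^\circ)^{-1}(\UU n^\circ-n^\circ_x)$ is diagonal, and it equals the diagonal part of $\UU n^\circ$. Thus
\[
\mathsf d=\tfrac i2\xi J+O(|U||\NN-J|),\qquad\operatorname{tr}\mathsf d=-\partial_x\log\det n^\circ .
\]
For any real $w=\xi+O(\xi^{-1})$, the function
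\begin{equation}\label{n}
n=n^\circ\exp\int_0^x(\mathsf d-\tfrac i2wJ)\,dx'
\end{equation}
is real and solves \eqref{block2}, and $nJn^{-1}=\NN$. When $\NN$ is periodic, $n$ is periodic exactly when $\frac i2w=\fint\mathsf d_{11}$. Suppose in addition that
\begin{equation}\label{Nbd}
|\NN-J|\les a/|\xi|\ \text{ for }|\xi|\ge10a,\qquad a(1+\|U\|_{L^1})\les\mu .
\end{equation}
Then $|w-\xi|+|n-I|\les\mu/|\xi|$ for $|\xi|\ge C\mu$.

For (i), take $w=\sqrt{\xi^2-4\s B^2}$, $y=\xi w$, and $\NN=(\xi J-2iQ(B))/w$. Then $n=n^\circ$, and the claims follow by expansion.

For (ii), note that the claim on $y$ follows from the Schwarz lemma once we know $y=\xi^2+\mathrm{const}+O(\mu)$.

\medskip\noindent
$\bullet$ {\bf Case 1:} $\s=-1$.\quad
Let $a=\mu$ and $U=a\operatorname{dn}(ax,k)$, where the complete elliptic integral $K(k)$ equals $\pi a$. Then $U$ is even, $2\pi$-periodic, and decreasing on $[0,\pi]$. Moreover, $\int_\T U=\pi$, $\int_\T U^2\ge2a$, and
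\[
U_x^2=(a^2-U^2)(U^2-a_0^2),\qquad a_0=a\sqrt{1-k^2}\les ae^{-\pi a}.
\]
With $c=a^2+a_0^2$, set
\[
\MM=(\xi^2+c-2U^2)J-2i\xi Q-2JQ_x,\qquad y=\sqrt{(\xi^2+c)^2-4a^2a_0^2}=\xi^2+c+O(1).
\]
Direct computation gives $\MM^2=y^2I$ and $\MM_x=[\UU,\MM]$. Thus $\NN=\MM/y$ satisfies \eqref{Nbd} and yields a stationary block. Since $U(x)\le\pi/(2|x|)$ for $|x|\le\pi$, we have $\int_\T U^2\cos x\ge2a-C$.

\medskip\noindent
$\bullet$ {\bf Case 2:} $\s=1$.\quad
Let $a=\sqrt\mu$ and $\ell=\lfloor a/\log^2a\rfloor$. The potential will consist of $2\ell$ dark solitons with almost equal velocities, all located in one third of the circle.

\smallskip\noindent
\emph{Step 1: the spectrum.}
Remove from $\C_+$ the slits $[j,j+ih_j]$, $|j|\le\ell$, where $h_{\pm\ell}=a$ and $h_j=0.9a$ otherwise. Let $w=\xi+O(\xi^{-1})$ map $\C_+$ conformally onto the resulting domain. The preimages of the slits are $2\ell+1$ real intervals, called gaps, placed symmetrically about $0$. We extend $w$ by reflection to their complement. Denote the outer gaps by $[-b,-\eta]$ and $[\eta,b]$, and let $E_0$ be the part of $[-\eta,\eta]$ outside the gaps. We claim that
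\begin{equation}\label{narrow}
\eta\les be^{-\pi a/(20\ell)},\qquad|E_0|\les\ell be^{-0.9\pi a}.
\end{equation}

Suppose that a rectangle of width $\delta$ and height $h$ lies in the slit domain and has its vertical sides on two slits. Let $I$ be the interval between the corresponding gaps, with center $\xi_I$. Use the metric $|d\xi|/|\xi-\xi_I|$ on the half-annulus $e^{-\pi}|I|/2<|\xi-\xi_I|<2e^\pi b$. The preimage of each horizontal segment of the rectangle has length at least $\pi$. The length-area inequality gives $\pi h/\delta\le\log(4b/|I|)+2\pi$. The choices $(\delta,h)=(2\ell,0.1a)$ and $(1,0.9a)$ prove \eqref{narrow}.

Both $w'$ and $\sqrt{\xi^2-b^2}$ change sign across the gaps. Cauchy's formula therefore gives
\begin{equation}\label{wprime}
\sqrt{\xi^2-b^2}\,w'(\xi)=\xi+\frac1\pi\int_{E_0}\frac{\sqrt{b^2-\ld^2}}{\ld-\xi}\,dw(\ld),\qquad\int_{E_0}dw=2\ell .
\end{equation}
Integrating from $b$ along the outer gap, we find $\Im w(\ld+i0)\le\sqrt{b^2-\ld^2}$ there, and $\Im w(b/4+i0)\ge\frac{\sqrt{15}}4b-8\ell$. Hence $a\le b\le1.04a$ for large $a$.

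\smallskip\noindent
\emph{Step 2: the isospectral set.}
Let $R_+$ and $R_-$ be the monic polynomials whose zeros are the right and left endpoints of the gaps. Put $R=R_+R_-$, and take $\sqrt R\sim\xi^{2\ell+1}$ holomorphic off the gaps. Let $\mathcal T$ be the set of traceless matrix polynomials $\MM=\xi^{2\ell+1}J+\cdots$ such that $i\MM$ is real, $\MM^2=RI$, and $\NN=\MM/\sqrt R$ satisfies $\NN_{11}>0$ on $E_0$. On $E_0$ we have $\NN_{11}^2-|\NN_{12}|^2=1$, so the last condition persists under continuous deformations.

Define $U$ by $\NN=J-2iQ(U)\xi^{-1}+\cdots$. Then $\NN_{11}=1+2|U|^2\xi^{-2}+\cdots$. As in \eqref{wprime},
\begin{equation}\label{Nrep}
\sqrt{\xi^2-b^2}\,\NN(\xi)=\xi J-2iQ(U)+\frac1\pi\int_{E_0}\frac{\sqrt{b^2-\ld^2}\,\NN(\ld)}{\ld-\xi}\,d\ld .
\end{equation}
Comparing the coefficients of $\xi^{-1}$, we obtain
\begin{equation}\label{deficit}
\Delta:=\frac{b^2}2-2|U|^2=\frac1\pi\int_{E_0}\sqrt{b^2-\ld^2}\,\NN_{11}(\ld)\,d\ld\ge0 .
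\end{equation}
Thus $|U|\le b/2$, and the measure in \eqref{Nrep} has total variation $O(b^2)$. It follows that $\mathcal T$ is bounded and that \eqref{Nbd} holds for families in $\mathcal T$.

The autonomous ODE $\MM_x=[\UU(\xi,U),\MM]$ preserves $\mathcal T$, so its solutions are global. They are also $2\pi$-periodic. To see this, define $n$ by \eqref{n} with the conformal map $w$. The fundamental matrix $n(x)e^{iwxJ/2}n(0)^{-1}$ of $\psi_x=\UU\psi$ is entire in $\xi$. By reflection, so is
\[
n(0)e^{-i\pi wJ}n(0)^{-1}=\cos(\pi w)I-i\,\frac{\sin(\pi w)}{\sqrt R}\,\MM(0).
\]
Their product at $x=2\pi$ is $n(2\pi)n(0)^{-1}$, which tends to $I$ at infinity. By Liouville's theorem, $n(2\pi)=n(0)$, and hence $\MM$ and $n$ are periodic. With $y=\xi\sqrt{\xi^2-b^2}$, every point of $\mathcal T$ thus gives a block.

\smallskip\noindent
\emph{Step 3: the Fourier coefficient.}
Choose $\MM(0)$ with $\MM_{11}=\frac12(R_++R_-)$ and $\MM_{12}=\frac12(R_--R_+)$. It belongs to $\mathcal T$, because $R_\pm/\sqrt R>0$ on $E_0$. The leading coefficient of $\MM_{12}$ gives $2|U(0)|=b-\frac12|E_0|$, so $\Delta(0)\le b|E_0|$. On $E_0$, we have $|\partial_x\NN_{11}|\le2|U||\NN_{12}|\le b\NN_{11}$. By \eqref{deficit} and \eqref{narrow},
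\[
0\le\Delta(x)\le e^{b|x|}\Delta(0)\le1\qquad\text{for }|x|\le2\pi/3 .
\]
On the other hand, \eqref{mass} gives $w=\xi-2\xi^{-1}\fint|U|^2+\cdots$. Inserting this into \eqref{wprime}, we get
\[
\fint\Delta\,dx=\frac1\pi\int_{E_0}\sqrt{b^2-\ld^2}\,dw\sim\ell a .
\]
Since $\cos x\le-\frac12$ for $2\pi/3\le|x|\le\pi$, we conclude that $-\fint\Delta\cos x\ges\ell a\sim\mu/\log^2\mu$.

\smallskip\noindent
\emph{Step 4: the evolution.}
For each $x$, solve
\begin{equation}\label{ODE}
n_t=\tfrac i2(y\varphi\NN)_-\,n,\qquad\NN=nJn^{-1},
\end{equation}
locally in time in the Wiener algebra of the circle $|\xi|=\rho$. The solution is real, smooth and periodic in $x$, and $n-I$ contains only negative powers. The matrix $V=(n_t-\frac i2y\varphi nJ)n^{-1}$ equals $-\frac i2(y\varphi\NN)_+$, which gives \eqref{block3}.

Put $X=(n_x+\frac i2wnJ)n^{-1}$ and $\MM=\sqrt R\,\NN$. Then $X_t=V_x+[V,X]$ and $\MM_t=[V,\MM]$. Hence $X_-$ and $\MM_-$ both solve the linear equation $Y_t=[V,Y]_-$ with zero data, and they vanish. Thus \eqref{block2} persists and $\MM$ stays in $\mathcal T$. Now \eqref{Nrep} gives, for as long as the solution exists,
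\[
(y\varphi\NN)_-=\frac1\pi\int_{E_0}\frac{\ld\varphi(\ld)\sqrt{b^2-\ld^2}\,\NN(\ld)}{\ld-\xi}\,d\ld=O\Big(\frac{\eta b^2}{|\xi|}\Big).
\]
By \eqref{narrow}, $\eta$ is smaller than any fixed negative power of $\mu$. So the solution of \eqref{ODE} exists up to $t=\mu$ and satisfies $|n(t)-n|\le1/|\xi|$. Choosing $C_0$ large ensures \eqref{block1} in all cases.
\end{proof}

\subsection{Gluing and the expansion indexed by chains}\label{SUB:glue}

Take finitely many blocks $(w_j,y_j,n_j)$ of radii $\rho_j$, and distinct integers $k_j$. Put $d_{ij}=|k_i-k_j|$. We assume that $\max_{i\ne j}\rho_j/d_{ij}$ is small, depending only on the number of blocks.

We place the $j$th block in the $p$-plane through the relation $p-k_j=w_j(\xi)$. By Rouch\'e's theorem, this determines $\xi$ when $|p-k_j|>2\rho_j$. A function on the annulus $3\rho_j<|p-k_j|<4\rho_j$ is \emph{$j$-regular} if, as a function of $\xi$, it extends holomorphically across the hole. Let $\mathcal H_j$ be the space of holomorphic functions on $|p-k_j|>3\rho_j$ with finite norm $\|h\|=\sup|p-k_j||h(p)|$.

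Let $f$ be holomorphic on the disc $D_j=\{|p-k_j|\le5\rho_j\}$, and view it as a function of $\xi$ near $|\xi|=\rho_j$. Write
\[
f/y_j=\varphi_j(f)+v_j(f)\xi^{-1}+\omega_j(f)\xi^{-2}+\cdots,\qquad\varphi_j(f)=(f/y_j)_+ ,
\]
and define
\[
\mathcal G_jf=-f_-,\qquad\A_jf=\omega_j(f)+v_j(f)w_j-y_j(f/y_j)_- .
\]
By \eqref{block1} and Cauchy's formula,
\begin{equation}\label{op}
\frac{\|\mathcal G_jf\|+\|\A_jf\|}{\rho_j}+|\omega_j(f)|+\rho_j|v_j(f)|+\rho_j^2\sup_{|\xi|\le2\rho_j}|\varphi_j(f)|\les\sup_{D_j}|f| .
\end{equation}
For $i\ne j$, both operators therefore map $\mathcal H_i$ to $\mathcal H_j$ with norm $O(\rho_j/d_{ij})$. Hence the linear systems
\begin{equation}\label{scalar}
z^{(j)}=\mathcal G_j\Big(p+\sum_{i\ne j}z^{(i)}\Big),\qquad q^{(j)}=\A_j\Big(p^2+\sum_{i\ne j}q^{(i)}\Big)
\end{equation}
have unique solutions, which are real. The function $z=p+\sum z^{(j)}$ is $j$-regular for every $j$. The function $q=p^2+\sum q^{(j)}$ satisfies
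\begin{equation}\label{qloc}
q=\omega_j+v_jw_j+y_j\varphi_j
\end{equation}
on the $j$th annulus, where $\omega_j$, $v_j$, $\varphi_j$ are evaluated at $f=q-q^{(j)}$.

Suppose that the $j$th block has a $\varphi_j$-evolution $n_j(x,t,\xi)$ on $[0,T]$. Given $\theta_j^0\in\R$, set
\[
\theta_j=k_jx-\omega_jt+\theta_j^0,\qquad m_j=e^{i\theta_jJ/2}\,n_j(x-v_jt,t,\xi)\,e^{-i\theta_jJ/2},
\]
and, for matrix functions $f$, put $\B_jf=-(fm_j^{-1})_-\,m_j$. Then $\|\B_jf\|\les\rho_j\sup_{D_j}|f|$. By Liouville's theorem, $\B_jf$ is the only $h\in\mathcal H_j$ for which $(f+h)m_j^{-1}$ is $j$-regular.

A \emph{chain} is a finite sequence $\mathbf j=(j_1,\dots,j_\ell)$ in which consecutive indices differ. Let $\Xi(\mathbf j)$ be $-i$ times the $(1,2)$ entry of the residue of $\B_{j_1}\cdots\B_{j_\ell}I$. Then
\begin{equation}\label{chain}
|\Xi(\mathbf j)|\le C^\ell\,\frac{\rho_{j_1}\cdots\rho_{j_\ell}}{d_{j_1j_2}\cdots d_{j_{\ell-1}j_\ell}} .
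\end{equation}

\begin{lemma}\label{LEM:glue}
The sum $u=\sum_{\mathbf j}\Xi(\mathbf j)$ is a smooth solution to \eqref{WNLS} on $\T\times[0,T]$, and $\|u\|_{L^2}^2\les\max_j\|\mathcal G_jp\|$.
\end{lemma}

\begin{proof}
The system $h_j=\B_j(I+\sum_{i\ne j}h_i)$ has a unique solution, given by the Neumann series. The function $m=I+\sum h_j$ is real, smooth in $(x,t)$, and periodic in $x$. Moreover, $mm_j^{-1}$ is $j$-regular for every $j$.

Let $\mathcal D$ be either of the operators $F\mapsto F_x+\frac i2pFJ$ and $F\mapsto F_t-\frac i2qFJ$. By \eqref{block2}, \eqref{block3}, and \eqref{qloc}, the function $(\mathcal Dm_j)m_j^{-1}$ is $j$-regular. By the product rule, so is $(\mathcal Dm)m_j^{-1}$. Choose a matrix polynomial $\mathsf P$ such that $F=\mathcal Dm-\mathsf P(z)m$ vanishes at infinity. Since $z$ is $j$-regular, so is $Fm_j^{-1}$. Writing $F=\sum F_j$ with $F_j\in\mathcal H_j$, we obtain $F_j=\B_j\sum_{i\ne j}F_i$. Hence $F=0$, and Lemma \ref{LEM:Lax} applies. The $L^2$-bound follows from \eqref{mass} and \eqref{scalar}.
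\end{proof}

\section{Proof of Theorem \ref{THM}\,(i)}

Smooth paths are dense in $C([0,T];H^s)$ for every $s$, so we may assume $-1<s<-\frac12$. We first treat $\M=\T$. By density, we may take
\[
\gamma(x,t)=\sum_{j=1}^{j_0}c_je^{i(\nu_jx-\tau_jt)},\qquad c_j\ne0,\quad\nu_j\in\Z,\quad\tau_j\in\R .
\]
Implicit constants may depend on $\gamma$, $s$, and $T$.

\subsection{Choice of the parameters}

Fix $\be\in(\frac12,-s)$ and $P\ge3$ with $2+P(1+2s)<0$. For an integer $L\to\infty$, set
\[
\mu=L^P,\qquad g=L^{-\be},\qquad K=L\mu/g,\qquad B=L^\be\log^2L .
\]
Fix an integer $\ell_0\ge2$ with $K(g+B/L)^{\ell_0}\to0$. Put $D=10j_0\ell_0$ and $L_j=(D+j)L$.

Let $\mathfrak m(x)$ be the $(1,1)$ entry minus the $(2,2)$ entry of the residue of the block in Proposition \ref{PROP:block}\,(ii), and let $\mathfrak m_{-1}=\fint\mathfrak me^{ix}$. By \eqref{block1} and \eqref{mass}, we have $|\mathfrak m|\les\mu$ and $|\mathfrak m_{-1}|\ges\mu/\log^2L$. Hence
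\[
\bar B_j:=\frac{|c_j|K}{(D+j)L_j|\mathfrak m_{-1}|}\qquad\text{satisfies}\qquad L^\be\les\bar B_j\les B .
\]
For each $j\le j_0$ we use two blocks.
\begin{itemize}
\item The \emph{low} block $j$ is the block of Proposition \ref{PROP:block}\,(i) with amplitude $B_j\in[\bar B_j/2,2\bar B_j]$, placed at $k_j=L_j+\nu_j$.
\item The \emph{high} block $j'$ is the block of Proposition \ref{PROP:block}\,(ii), dilated by $L_j$ and placed at an integer $K_j$ such that
\begin{equation}\label{Kj}
k_j^2-2\s\bar B_j^2-2L_jK_j=-2\s KL+O(L).
\end{equation}
\end{itemize}
Then $K_j=\s K/(D+j)+O(L)$. Low blocks have radii $O(B)$ and high blocks have radii $O(gK)$. The distance between two low blocks is comparable to $L$, and all other distances are comparable to $K$. Thus Subsection \ref{SUB:glue} applies.

\begin{lemma}\label{LEM:tune}
There are amplitudes $B_j=(1+o(1))\bar B_j$ and a real number $\Omega=-(2\s+o(1))KL$ such that
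\begin{equation}\label{res}
\omega_j-L_jv_{j'}=\Omega+\tau_j,\qquad j=1,\dots,j_0 .
\end{equation}
Moreover, $|\varphi_{j'}|\le2$ for $|\xi|\le2\rho_{j'}$.
\end{lemma}

\begin{proof}
Consider any block, placed at $k$, and write $y=w^2+y_0+e$ with $y_0$ constant and $e(\infty)=0$. Since $p^2=y+(k^2-y_0)+2kw-e$, we have
\[
\A p^2=e,\qquad(\omega,v,\varphi)(p^2)=(k^2-y_0,2k,1).
\]
By Proposition \ref{PROP:block}, $\|e\|\les B^3$ for low blocks, and $\|e\|\les L^3\mu^2=Lg^2K^2$ for high blocks.

If $f$ is affine, then $\A f=0$ and $(\omega,v,\varphi)(f)=(f(k),f'(k),0)$. We may therefore apply \eqref{op} after subtracting the affine part of $f$. In particular, $\A_j\colon\mathcal H_i\to\mathcal H_j$ has norm $O((\rho_j/d_{ij})^3)$. Now \eqref{scalar} gives
\[
\|q^{(j')}\|\les Lg^2K^2,\qquad\|q^{(j)}\|\les B^3+(B/K)^3Lg^2K^2\les B^3 .
\]
Let $H=\sum_jq^{(j')}$. Then $|H(0)|\les g^2KL$ and $|H(k_j)-H(0)|\les g^2L^2$. Using \eqref{op} in the same way, we obtain $\varphi_{j'}=1+o(1)$ and
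\[
\omega_j=k_j^2-2\s B_j^2+H(0)+O(B^3/L+g^2L^2),\qquad v_{j'}=2K_j+O(g^2L).
\]

Set $\Omega=H(0)-2\s KL$. Since $\frac12<\be<1$, each of $L$, $B^3/L$, and $g^2L^2$ is $o(L^{2\be})$. By \eqref{Kj},
\[
\omega_j-L_jv_{j'}-\Omega-\tau_j=-2\s(B_j^2-\bar B_j^2)+o(\bar B_j^2),
\]
uniformly on the box $\prod_j[\bar B_j/2,2\bar B_j]$. The left-hand sides are continuous in $(B_1,\dots,B_{j_0})$. By the Poincar\'e--Miranda theorem, they have a common zero, and there $B_j/\bar B_j\to1$.
\end{proof}

Since $L_j^2T\le\mu$, the required evolutions exist on $[0,T]$. Let $u$ be the solution from Lemma \ref{LEM:glue}; its phases $\theta_j^0$ are chosen below. For each block we have $\mathcal Gp=\xi-w$, so
\begin{equation}\label{L2}
\|u\|_{L^2}^2\les L^2\mu=gKL .
\end{equation}

\subsection{Multilinear estimates}

\begin{proposition}\label{PROP:main}
For suitable phases, $u=e^{-i\Omega t}\gamma+o(1)$ in $C([0,T];H^s(\T))$.
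\end{proposition}

\begin{proof}
Consider a chain with $a\ge1$ low entries and $b$ high entries. Fix one low entry, and assign to every other entry the adjacent link pointing towards it. Then \eqref{chain} gives
\begin{equation}\label{chain2}
|\Xi(\mathbf j)|\le C^{a+b}B(B/L)^{a-1}g^b .
\end{equation}
If $a=0$, it gives $|\Xi(\mathbf j)|\le C^bKg^b$. Hence the chains longer than $\ell_0$ contribute $o(1)$ in $L^\infty$. We divide the remaining finitely many chains into four classes.

\medskip\noindent
$\bullet$ {\bf Case 1:} $a,b\ge1$ and $a+b\ge3$.\quad
By \eqref{chain2}, $|\Xi(\mathbf j)|\les Bg(g+B/L)\to0$.

\medskip\noindent
$\bullet$ {\bf Case 2:} $b=0$.\quad
For any block, let $\B_j^0$ be defined as $\B_j$, with $\theta_j$ replaced by $0$. Then
\[
\B_jf=\B_j^0(fe^{i\theta_jJ/2})e^{-i\theta_jJ/2}.
\]
This operator acts on each row of $f$ separately. A transition from the first column to the second carries the factor $e^{i\theta_j}$, and the reverse transition carries $e^{-i\theta_j}$. Thus $\Xi(\mathbf j)$ is a sum of at most $2^{\ell_0}$ terms
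\begin{equation}\label{phase}
A(x,t)\,e^{i\sum r_j\theta_j},\qquad r_j\in\Z,\quad\sum r_j=1,\quad\sum|r_j|\le\ell_0,
\end{equation}
where $A$ is built from the $\B_j^0$ and obeys \eqref{chain}. When all entries are low, $A$ is independent of $x$, and our choice of $D$ gives $|\sum r_jk_j|\ge L$. Therefore $\|\Xi(\mathbf j)\|_{H^s}\les BL^s\to0$.

\medskip\noindent
$\bullet$ {\bf Case 3:} $a=0$.\quad
Let $u_{\rm hi}$ be the sum over these chains. In \eqref{phase}, we now have $|\sum r_jK_j|\ge K/(2D)$. By \eqref{deriv}, $|\partial_x^kA|\les_kK(gK)^k$. Integration by parts shows that the Fourier coefficients of $u_{\rm hi}$ at frequencies of size at most $K/(4D)$ are $O(Kg^k)$ for every $k$. Their contribution is $o(1)$, since $g$ is a negative power of $K$.

All the other chains sum to $O(B)$ in $L^\infty$, so $\|u_{\rm hi}\|_{L^2}^2\les L^2\mu$ by \eqref{L2}. Hence
\[
\|u_{\rm hi}\|_{H^s}^2\les K^{2s}L^2\mu+o(1)\le L^{2+P(1+2s)}+o(1)\to0 .
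\]

\medskip\noindent
$\bullet$ {\bf Case 4:} $a=b=1$.\quad
Let $\mathsf a_i$ be the residue of $m_i$. For a constant matrix $F$, we have $\B_iF=F(m_i-I)$. For two different blocks $i$ and $l$, we have on $D_i$
\[
m_l-I=\frac{\mathsf a_l}{k_i-k_l}+O\Big(\frac{\rho_l(\rho_i+\rho_l)}{d_{il}^2}\Big).
\]
Thus, for a low block $j$ and a high block $l'$, the residue of $\B_j\B_{l'}I+\B_{l'}\B_jI$ is
\[
\frac{[\mathsf a_{l'},\mathsf a_j]}{k_j-K_l}+O(Bg^2).
\]
The matrix $\mathsf a_j$ has zero diagonal, and $(\mathsf a_j)_{12}=iB_je^{i\theta_j}$. By Proposition \ref{PROP:block}\,(ii),
\[
(\mathsf a_{l'})_{11}-(\mathsf a_{l'})_{22}=L_l\,\mathfrak m(L_l(x-v_{l'}t))+O(L).
\]
Therefore, uniformly in $(x,t)$,
\[
\Xi(j,l')+\Xi(l',j)=\frac{B_jL_l}{k_j-K_l}\,\mathfrak m\big(L_l(x-v_{l'}t)\big)e^{i\theta_j}+o(1).
\]
The main term is $O(\log^2L)$, and its frequencies are $\nu_j+L_j+rL_l$ with $r\in\Z$. These have size at least $L/2$, and so contribute $o(1)$ in $H^s$, unless $l=j$ and $r=-1$. By \eqref{res}, that one mode equals
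\[
\frac{B_jL_j\mathfrak m_{-1}e^{i\theta_j^0}}{k_j-K_j}\,e^{-i\Omega t}e^{i(\nu_jx-\tau_jt)} .
\]
The modulus of its coefficient tends to $|c_j|$, by the definition of $\bar B_j$. We choose $\theta_j^0$ to match the argument of $c_j$.
\end{proof}

It remains to remove the phase $e^{-i\Omega t}$. We use the effect, found by Molinet \cite{Mo}, of mass placed at very high frequency. By Oh--Sulem \cite[Theorem 2.1]{OS}, if initial data for \eqref{WNLS} converge weakly in $L^2(\T)$, then the solutions converge weakly in $L^2(\T)$, uniformly on $[0,T]$. In particular, they converge in $C([0,T];H^s)$.

Fix a large $L$, and put $\mu_0=-\s\Omega/4-\fint|u|^2$. This number is positive by Lemma \ref{LEM:tune} and \eqref{L2}. Let $u_k$ solve \eqref{WNLS} with data $u(0)+\sqrt{\mu_0}\,e^{ikx}$. As $k\to\infty$, we have $u_k\to u$ in $C([0,T];H^s)$ and $\fint|u_k|^2\to-\s\Omega/4$. Hence the smooth solutions $e^{-4i\s t\fint|u_k|^2}u_k$ of \eqref{NLS} converge to $e^{i\Omega t}u$. Together with Proposition \ref{PROP:main}, this proves Theorem \ref{THM}\,(i) on $\T$.

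\subsection{The focusing equation on the line}

We recall the multisoliton formula \cite{ZS,FT}. Take distinct $\ka_j>0$ and nonzero $\be_j\in\C$. Let $V$ be the matrix with columns $v_j=(b_j,1)^{\mathsf t}$, where $b_j=\be_je^{-\ka_jx+i\ka_j^2t}$. Then
\begin{equation}\label{sol}
u=(V\mathsf G^{-1}V^\dagger)_{12},\qquad\mathsf G_{jk}=\frac{v_j^\dagger v_k}{\ka_j+\ka_k},
\end{equation}
is a Schwartz solution; here $\dagger$ is the conjugate transpose. The formula is unchanged when each $v_j$ is multiplied by a nonzero scalar.

For two solitons with $b_j=e^{-\ka_jx+i\theta_j}$, it gives the bound state (cf.\ \cite{SaY})
\[
P_\ka(x,\theta)=\frac{\ka_2^2-\ka_1^2}{2\ka_1\ka_2}\cdot\frac{\ka_2C_1e^{i\theta_2}-\ka_1C_2e^{i\theta_1}}{A-\cos(\theta_2-\theta_1)} .
\]
Here $C_j=\cosh\ka_jx$, $S_j=\sinh\ka_jx$, and
\[
2A=X+X^{-1}+\big(X^{1/2}S_1-X^{-1/2}S_2\big)^2>2,\qquad X=\frac{\ka_1C_2}{\ka_2C_1}.
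\]
For $\ka=(1,\sqrt2)$, consider the smooth function
\[
\Phi(\theta)=\int_\R P_\ka(x,\theta)\,dx=\sum_{k\in\Z}\Phi_ke^{i((1-k)\theta_1+k\theta_2)} .
\]
We claim that $\Phi_{-1}\ne0$. Define $r\in(0,1)$ by $r+r^{-1}=2A$. Since
\[
(A-\cos\phi)^{-1}=(A^2-1)^{-1/2}\sum_kr^{|k|}e^{ik\phi},
\]
the coefficient $\Phi_{-1}$ is the integral of $r-X$ against a positive weight. The inequality $2A\ge X+X^{-1}$ gives $r\le X$, and this is strict for large $|x|$. Thus $\Phi_{-1}<0$.

Since $s<-\frac12$, Dirac masses belong to $H^s(\R)$ and span a dense subspace. We may thus take $\gamma$ to be a finite sum of terms $ce^{i\tau t}\delta_{x_0}$. As $M\to\infty$, uniformly in $\theta$ and $\al$,
\begin{equation}\label{avg}
\sum_{l=1}^M\Phi\Big(\theta_1+\al+\frac{2\pi l}M,\ \theta_2+\al+\frac{4\pi l}M\Big)=M\Phi_{-1}e^{i\al}e^{i(2\theta_1-\theta_2)}+o(1).
\end{equation}
For large $M$, we can write $c=M\Phi_{-1}(e^{i\al_+}+e^{i\al_-})$. Apply \eqref{avg} with $\al=\al_\pm$ and $\theta_k=(kN^2+\tau)t$, so that $2\theta_1-\theta_2=\tau t$. Then move the Dirac masses slightly apart. In this way $\gamma$ is approximated to any accuracy, uniformly in $N$, by a finite sum
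\begin{equation}\label{deltas}
\sum_\nu\Phi\big(\theta_1^\nu+(N^2+\tau_\nu)t,\ \theta_2^\nu+(2N^2+\tau_\nu)t\big)\,\delta_{x_\nu}.
\end{equation}
The points $x_\nu$ are distinct, and $x_\nu$, $\theta^\nu$, $\tau_\nu$ do not depend on $N$.

Now let $N\to\infty$, and put $\ka_{\nu,k}^2=kN^2+\tau_\nu+\nu/N$ for $k=1,2$. Since $P_\ka(x,\theta)=NP_{\ka/N}(Nx,\theta)$, the sum \eqref{deltas} differs by $o(1)$ in $C([0,T];H^s)$ from
\begin{equation}\label{breathers}
\sum_\nu P_{\ka_\nu}\big(x-x_\nu,\ (\theta_k^\nu+\ka_{\nu,k}^2t)_{k=1,2}\big).
\end{equation}
It remains to approximate \eqref{breathers} by \eqref{sol}. We use two observations.

First, suppose that a column $v_l$ in \eqref{sol} is $(1,0)^{\mathsf t}$ or $(0,1)^{\mathsf t}$. Taking the Schur complement, we may delete it, provided that every other $b_j$ is multiplied by $\frac{\ka_j-\ka_l}{\ka_j+\ka_l}$ or by its inverse, respectively. The $\ka$'s are separated by $\ges N^{-2}$, so these factors have moduli between $N^{-C}$ and $N^C$.

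Second, if the $v_j$ are unit vectors, then $\mathsf G$ is bounded below by the least eigenvalue of the matrix $((\ka_j+\ka_k)^{-1})$. By Cauchy's determinant formula, this eigenvalue is at least $N^{-C}$. Hence \eqref{sol} is a Lipschitz function of the unit vectors, with constant $N^C$.

For each $\nu$, replace the columns belonging to $\nu'\ne\nu$ by $(1,0)^{\mathsf t}$ if $x_{\nu'}>x_\nu$, and by $(0,1)^{\mathsf t}$ otherwise. By the first observation, we can choose $\be_{\nu,1}$ and $\be_{\nu,2}$ so that the result is the $\nu$th term of \eqref{breathers}. Then $N^{-C}\le|b_{\nu,k}|e^{\ka_{\nu,k}(x-x_\nu)}\le N^C$. On the set where $x_\nu$ is the nearest center, the second observation shows that \eqref{sol} and \eqref{breathers} differ by at most
\[
N^C\sum_{\nu'\ne\nu}e^{-N|x-x_{\nu'}|/2}.
\]
So their difference tends to zero in $L^1(\R)\subset H^s(\R)$, uniformly in $t$. This completes the proof of Theorem \ref{THM}\,(i).

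\section{Proof of Theorem \ref{THM}\,(ii)}

It suffices to find a smooth path that is not a limit of smooth solutions in $C([0,T];H^{-1/2})$.

\subsection{The focusing case}

Consider the system $\psi_x=(\frac12J+Q(f))\psi$. On $\T$, let $\mathcal I(f)$ be the trace of its monodromy matrix. On $\R$, let $\mathcal I(f)=\lim_{x\to\infty}e^{-x/2}\psi_1$, where $e^{-x/2}\psi\to(1,0)^{\mathsf t}$ as $x\to-\infty$. In both cases $\mathcal I$ is conserved by \eqref{NLS} and is not constant \cite{FT}. By the next lemma, no smooth path with $\mathcal I(\gamma(0))\ne\mathcal I(\gamma(T))$ is a limit of solutions.

\begin{lemma}
Let $\s=-1$. On Schwartz functions on $\R$, or smooth functions on $\T$, the functional $\mathcal I$ is continuous for the $H^{-1/2}$-norm.
\end{lemma}

\begin{proof}
We use the classical bound of a unitary holonomy by the integral of the curvature. Fix $f$, and consider $f+v$ with $\|v\|_{H^{-1/2}}=\eps\le1$. Put $v_y=e^{-y|D|}v$, so that $\int_0^1\|v_y\|_{L^2}^2dy\les\eps^2$. The matrices
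\[
A=Q(f+v_y),\qquad B=Q(i\operatorname{sgn}(D)v_y)
\]
belong to $\mathfrak{su}(2)$, and $\partial_yA=\partial_xB$. Let $G\in SU(2)$ solve $\partial_yG=BG$ with $G|_{y=0}=I$. Then
\[
\partial_y(G^{-1}AG-G^{-1}G_x)=G^{-1}[A,B]G .
\]
The integral $F$ of the right-hand side over $0\le y\le1$ satisfies $\|F\|_{L^1}\les_f\eps$. The matrix $g=G|_{y=1}$ satisfies $\|g-I\|_{L^2}\les\eps$. If $\psi$ solves the system for $f+v$, then
\[
(g\psi)_x=(\tfrac12J+\mathsf P)g\psi,\qquad\mathsf P=Q(f+v_1)-gFg^{-1}+\tfrac12(gJg^{-1}-J).
\]
The diagonal entries of $gJg^{-1}-J$ are $O(|g-I|^2)$. Thus $\mathsf P-Q(f)$ is $O(\eps)$ in $L^1+L^2$, and its diagonal is $O(\eps)$ in $L^1$.

On $\T$, the function $g$ is periodic, and the lemma follows from Gronwall's inequality. On $\R$, we have $g\to I$ at $\pm\infty$. Remove the diagonal of $\mathsf P$ by the bounded factors $\exp\int_{-\infty}^x\mathsf P_{kk}$, and let $\wt{\mathsf P}$ be the resulting off-diagonal matrix. Volterra iteration gives
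\[
\mathcal I(f+v)=e^{\int\mathsf P_{11}}\sum_{k\ge0}\ \int_{y_1<x_1<\dots<y_k<x_k}\ \prod_{l=1}^ke^{y_l-x_l}\wt{\mathsf P}_{21}(y_l)\wt{\mathsf P}_{12}(x_l)\,dy_ldx_l .
\]
The $k$th term is continuous on $L^1+L^2$ and is bounded by $(C\|\wt{\mathsf P}\|_{L^1+L^2}^2)^k/k!$. Hence $\mathcal I(f+v)\to\mathcal I(f)$.
\end{proof}

\subsection{The defocusing case}\label{SUB:def}

Let $\s=1$ and $\M=\T$. The group is now $SU(1,1)$, which is not compact, so we must use the dynamics. Finite-gap potentials are dense in $L^2$ \cite{GK}, and the flow is continuous in $L^2$ \cite{Bo}. It therefore suffices to consider finite-gap solutions $u$. All constants below are independent of $u$. We recall the following standard facts \cite{MO,GK,GH}.

\begin{enumerate}
\item[(F1)] The spectrum $E$ of $\psi_x=\UU\psi$ is independent of $t$, and equals $\R$ minus finitely many bounded gaps. The Floquet multipliers are $e^{\pm i\pi p(z)}$, where $p=z+O(z^{-1})$ maps $\C_+$ conformally onto $\C_+$ minus vertical slits based at integers. The gaps are mapped onto the slits.
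\item[(F2)] For $z\in\C_+$, the Floquet eigenvectors at $(x,t)$ are $(\al,1)^{\mathsf t}$ and $(1,\be)^{\mathsf t}$, with $|\al|,|\be|<1$. The functions $\al,\be$ are algebraic in $z$, and are holomorphic and zero at infinity. We have $\be=\bar\al$ on $E$, and $|\al|=|\be|=1$ on the gaps.
\item[(F3)] For $|\zeta|=1$, the function $(\zeta\al+\bar\zeta)(\zeta+\bar\zeta\be)$ has at most one zero in each open gap, and it is simple. This zero is a Dirichlet eigenvalue.
\item[(F4)] The transfer matrix $\TT(z)$ of \eqref{Lax} from $(x_0,t_0)$ to $(x,t)$ is entire and real, has determinant one, and maps Floquet eigenvectors to Floquet eigenvectors. For large $|z|$ it equals $me^{i\Theta J/2}m_0^{-1}$, where
\[
\Theta=z(x-x_0)-z^2(t-t_0)
\]
and $m$, $m_0$ are holomorphic and equal to $I$ at infinity.
\end{enumerate}

Put $\Gamma=\Im(p-z)\ge0$, so that $p(z)-z=\frac1\pi\int_\R\frac{\Gamma(\ld)}{\ld-z}d\ld$. Every solution of $\psi_x=\UU\psi$ satisfies
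\begin{equation}\label{Jform}
\partial_x(|\psi_2|^2-|\psi_1|^2)=\Im z\,(|\psi_1|^2+|\psi_2|^2).
\end{equation}
Integrating the logarithmic derivative over a period, we obtain
\begin{equation}\label{Gamma}
\fint\frac{|\al|^2}{1-|\al|^2}\,dx=\fint\frac{|\be|^2}{1-|\be|^2}\,dx=\frac{\Gamma(z)}{2\Im z}.
\end{equation}
For $N_0\ge1$, define the conserved quantity
\[
\E(N_0)=\int_{N_0}^\infty\Gamma(ir)\,\frac{dr}r\sim\int_\R\frac{\Gamma(\ld)}{N_0+|\ld|}\,d\ld
\]
and the function
\[
h(t)=\int_{N_0}^\infty\sup_x\frac{|\partial_z\al(ir)|}{1-|\al(ir)|^2}\,dr .
\]
We first show that $u(t)$ controls $\E$ whenever $h(t)$ is small.

\begin{lemma}\label{LEM:static}
There is $c_0>0$ such that $h(t)\le c_0$ implies
\[
\E(N_0)\les\|u(t)\|_{H^{-1/2}}^2\qquad\text{and}\qquad\Big|\fint u(t)\,dx\Big|\les N_0+\E(N_0).
\]
\end{lemma}

\begin{proof}
Write $\al=\al(ir,x,t)$, $\E=\E(N_0)$, and $X=L^2((N_0,\infty)\times\T)$. We have $|\al|\le h$. By \eqref{Gamma}, Cauchy's estimate, and Harnack's inequality,
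\[
\|\al\|_X^2\sim\E,\qquad\|r\partial_r\al\|_X^2\les\E .
\]
Define
\[
g=\frac1{\sqrt{1-|\al|^2}}\begin{pmatrix}1&\al\\ \bar\al&1\end{pmatrix}e^{i\vartheta J},\qquad\vartheta=\int_r^\infty\frac{\Im(\bar\al\,\partial_r\al)}{1-|\al|^2}\,dr',
\]
and $c=e^{-2i\vartheta}/(1-|\al|^2)=1+O(h^2)$. Using the Riccati equation $\al_x+r\al=u-\bar u\al^2$, we compute
\[
g^{-1}\partial_rg=Q(b),\qquad g^{-1}Q(u)g-g^{-1}g_x=Q(v)+iAJ,
\]
where $b=c\,\partial_r\al$, $v=cr\al$, and $A$ is real-valued. Differentiating the second identity in $r$ gives
\[
\partial_rv=2iAb-b_x,\qquad\partial_rA=2\Im(v\bar b).
\]
As $r\to\infty$, we have $v\to u$ and $A\to0$. Therefore $\|A\|_{L_x^1}\les\E$, and
\begin{equation}\label{urep}
u=v-\partial_x\int_r^\infty b\,dr'+O_{L_x^1}(h\E).
\end{equation}
Averaging in $x$ at $r=N_0$ proves the second claim.

By Hardy's inequality, $-\int_r^\infty b\,dr'=\al+O_X(h^2\sqrt\E)$. Applying $(r+\partial_x)^{-1}$ to \eqref{urep}, we get $\al=f_1+f_2$ with
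\[
\|f_1\|_X\les\|u\|_{H^{-1/2}}+h^2\sqrt\E,\qquad\|f_2\|_{L_x^1}\les h\E/r .
\]
Integration by parts in $r$ now yields
\[
\E\sim\|\al\|_X^2=-2\Re\iint\bar\al\,(r-N_0)\partial_r\al\,dxdr\les\|u\|_{H^{-1/2}}\sqrt\E+h^2\E .
\]
This proves the first claim when $c_0$ is small.
\end{proof}

The next proposition says that $h(t)$ is small at typical times.

\begin{proposition}\label{PROP:disp}
There is $N_*$ such that, if $N_0\ge N_*$ and $\E(N_0)\le1$, then
\[
\fint_Ih(t)\,dt\les\E(N_0)+N_0^{-1/32}
\]
for every interval $I$ of length at least $1/N_0$.
\end{proposition}

Assuming this, we finish the proof of Theorem \ref{THM}\,(ii). Fix a small $\delta>0$, and then $N_1\ge\max(N_*,3/T,\delta^{-32})$. If $N_0\ge N_1$ and $\E(N_0)\le\delta$, every interval of length $T/3$ contains a time at which $h\le c_0$.

Suppose that $\|u(t)\|_{H^{-1/2}}\le\eps$ on $[0,T/3]$, where $\eps^2\ll\delta$. If $\E(N_1)>\delta$, then $\E(N_0)=\delta$ for some $N_0>N_1$. Lemma \ref{LEM:static} would give $\delta\les\eps^2$, a contradiction. Hence $\E(N_1)\le\delta$. By Lemma \ref{LEM:static} again, $|\fint u(t)\,dx|\le CN_1$ for some $t\in[2T/3,T]$. Thus a path that vanishes on $[0,T/3]$ and equals the constant $2CN_1$ on $[2T/3,T]$ is not a limit of solutions.

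\subsection{Proof of Proposition \ref{PROP:disp}}

Fix $N\ge N_0$, and set
\[
\ka=N^{3/4},\qquad\Lambda=N^{9/8},\qquad\tau=\frac1{\ka\Lambda},\qquad\epsilon_N=N^{-1/32}+N\int_N^\infty\Gamma(ir)\,\frac{dr}{r^2}.
\]
By Harnack's inequality, $\Gamma(iN)\les\epsilon_N\les1$. Also, $\int_{N_0}^\infty\epsilon_N\,dN/N\les\E(N_0)+N_0^{-1/32}$. It therefore suffices to prove, for every $t_0$, that
\begin{equation}\label{goal}
\fint_{t_0}^{t_0+\tau}\sup_x\frac{N|\partial_z\al(iN)|}{1-|\al(iN)|^2}\,dt\les\epsilon_N .
\end{equation}

Let $\varpi$ be the harmonic measure of the half-plane $\Im z>\ka$ at $iN$. We call a function $f$ on the line $\Im z=\ka$ \emph{negligible} if $|f|\le f_1+f_2$, where
\[
\|f_1\|_{L^1(\varpi)}+\|f_2\|_{L^2(\varpi)}^2\les\epsilon_N .
\]
Suppose that $F$ is holomorphic in this half-plane, and that $\Re F$ is bounded with negligible boundary values. The $L^2$ and weak $L^1$ bounds for conjugate functions then give
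\begin{equation}\label{conj}
\int\min\big(1,|F-i\Im F(iN)|^2\big)\,d\varpi\les\epsilon_N .
\end{equation}

Let $G$ be the Green function of $\C\setminus E$, normalized by $\Delta G=-2\pi\delta$. Let $M$ be the even extension of $\Im p$ to $\C$. It is harmonic off $E$, vanishes on $E$, and satisfies $M\ge|\Im z|$.

\begin{lemma}\label{LEM:Green}
For $z\in\C_+$ and $\mu\in\R\setminus E$, we have
\begin{equation}\label{Green}
G(z,\mu)\les\frac{M(z)M(\mu)}{|z-\mu|^2}.
\end{equation}
If the points $\mu_k$ lie in distinct gaps, then $W=\sum_kG(\cdot,\mu_k)$ is negligible.
\end{lemma}

\begin{proof}
For $y\ge0$, the function $M-(\Im z-y)_+$ is nonnegative and superharmonic off $E$. Its Riesz decomposition gives $\int G(\ld\pm iy,\mu)\,d\ld\le2\pi M(\mu)$. Extended by zero, $G(\cdot,\mu)$ is subharmonic off $\mu$. The mean value inequality thus gives $G(z,\mu)\les M(\mu)/|z-\mu|$.

This proves \eqref{Green} if $\Im z\ge|z-\mu|/4$. Otherwise, let $\ld=\Re z$ and $R=|z-\mu|/2$. The function
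\[
z'\mapsto2M(z')/R+\Re\big((z'-\ld)^2\big)/R^2
\]
is harmonic off $E$, nonnegative on $E$, and at least $1$ on $|z'-\ld|=R$. The maximum principle on this disc gives \eqref{Green}.

We need two counting estimates. The function $\Re p'$ is the Poisson integral of the positive measure $d\Re p$, which has mass at least one between consecutive $\mu_k$. Since $|p'|\le M(z)/\Im z$, it follows that
\begin{equation}\label{count1}
\sum_k\frac{\Im z}{|z-\mu_k|^2}\les\frac{M(z)}{\Im z}\qquad\text{for }\Im z\ge1 .
\end{equation}
Next, with $M_k=M(\mu_k)$, we claim that
\begin{equation}\label{count2}
\sum_{|\mu_k|\le r}\min(M_k,M_k^2)\les r\Gamma(ir)\qquad\text{for }r\ge N_0 .
\end{equation}

We use a theorem of Rohde--Wong \cite[Theorem 1.2]{RW}: if $S\subset\{\frac12<|z|<1\}$ and $\mathbb D\setminus S$ is a simply connected domain with conformal radius $\varrho$ at $0$, then $-\log\varrho$ is comparable to the Euclidean area of the hyperbolic $1$-neighborhood of $S$. Let $S$ be the image of the slits under a M\"obius map $\C_+\to\mathbb D$ sending $p(ir)$ to $0$. Since $\E(N_0)\le1$, we have $p(z)=z+O(1)$ when $|z|\sim\Im z\sim r$. So the theorem applies if $N_*$ is large. As $|p'(ir)-1|\le\Gamma(ir)/r$,
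\[
-\log\varrho=\log\frac{M(ir)}{r|p'(ir)|}\les\frac{\Gamma(ir)}r .
\]
Let $|\mu_k|\le r$. Since $\Re p'>0$, we have $M_k\le M(\mu_k+ir)\les r$. Each real half-line ending at $\mu_k$ has harmonic measure at least $\frac14$ at $ir$, and its image lies on one side of the vertical line through $p(\mu_k)$. This forces $|\Re p(\mu_k)|\les r$. The hyperbolic neighborhoods of the corresponding slits therefore contain disjoint rectangles, of areas $\ges\min(M_k,M_k^2)$, on which the M\"obius map has Jacobian $\sim r^{-2}$. This proves \eqref{count2}. Integrating it against $Nr^{-3}dr$, we obtain
\begin{equation}\label{count3}
\sum_k\frac{N\min(M_k,M_k^2)}{N^2+\mu_k^2}\les\epsilon_N .
\end{equation}

Let $\Im z=\ka$ and $|\Re z|\le\Lambda$. Then $\Gamma(z)\les(\Lambda/\ka)\Gamma(i\Lambda)\les\ka$, so $M(z)\les\ka$ and
\[
W(z)\les\sum_k\frac{\ka M_k}{|z-\mu_k|^2}.
\]
By \eqref{count3}, the terms with $M_k\ge1$ have total $L^1(\varpi)$-norm $O(\epsilon_N)$. By Cauchy--Schwarz, \eqref{count1}, and \eqref{count3}, the sum of the others has squared $L^2(\varpi)$-norm $O(\epsilon_N)$ on this segment. Finally, $W$ is positive and harmonic in $\C_+$, so
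\[
\int_{|\Re z|>\Lambda}W\,d\varpi\les\frac N\Lambda W(i\Lambda)\les\frac N\Lambda .
\]
In the last step we used \eqref{Green}, \eqref{count1}, and \eqref{count3} with $\Lambda$ in place of $N$.
\end{proof}

We now prove \eqref{goal} by comparing $\partial_z\al(iN)$ with a free Schr\"odinger wave.

\smallskip\noindent
\emph{Step 1: normalization.}
Divide $\T$ into equal arcs with lengths in $[\frac1{2\ka},\frac1\ka]$. By \eqref{Gamma}, we can choose a point $x_0$ in each arc so that the functions $\al_0,\be_0$ at $(x_0,t_0)$ satisfy
\begin{equation}\label{base}
\sum_{x_0}\int\Big(\frac{|\al_0|^2}{1-|\al_0|^2}+\frac{|\be_0|^2}{1-|\be_0|^2}\Big)d\varpi\les\Gamma(iN).
\end{equation}
Let $x$ lie in the arc of $x_0$, and let $0\le t-t_0\le\tau$. Choose a constant matrix $g\in SU(1,1)$ such that
\[
g\TT\binom1{\be_0}=e_+\binom1{\wt\be},\qquad g\TT\binom{\al_0}1=e_-\binom{\wt\al}1,\qquad\wt\al(iN)=0 .
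\]
Here $\wt\al$ and $\wt\be$ are the images of $\al$ and $\be$ at $(x,t)$ under automorphisms of the disc. The quantity to be estimated in \eqref{goal} is $N|\wt\al'(iN)|$.

The function
\[
\mathcal J=\log\frac{|1-\al\be|^2}{(1-|\al|^2)(1-|\be|^2)}
\]
is invariant under $SU(1,1)$. Put $Y=\frac{|\al|^2}{1-|\al|^2}+\frac{|\be|^2}{1-|\be|^2}$. Then $\mathcal J\le2Y$. By \eqref{Jform} and the constancy of the Wronskian, $|\partial_x\mathcal J|\le2Y\Im z$. Hence \eqref{Gamma} gives $\sup_x\mathcal J\les\Gamma(z)$ for $\Im z\ge1$. The function $\log|1-\wt\al\wt\be|$ is bounded and harmonic for $\Im z\ge\ka$, and vanishes at $iN$. Therefore
\begin{equation}\label{Szego}
\int\Big(\log\frac1{1-|\wt\al|^2}+\log\frac1{1-|\wt\be|^2}\Big)d\varpi=\int\mathcal J\,d\varpi\les\Gamma(iN).
\end{equation}

\smallskip\noindent
\emph{Step 2: the factors $e_\pm$.}
By (F4), there are bounded holomorphic functions $\ell_\pm$ on $\Im z\ge\ka$ with
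\[
e_\pm=(1-\al_0\be_0)\,e^{\pm i\Theta/2+\ell_\pm}.
\]
We claim that $\Re\ell_\pm$ are negligible. Since $\det g\TT=1$, we have
\[
\Re(\ell_++\ell_-)=-\log|1-\al_0\be_0|-\log|1-\wt\al\wt\be|,
\]
which is negligible by \eqref{base} and \eqref{Szego}.

To treat the difference, let $|\zeta|=1$ and consider
\[
F_\zeta=\frac{e_-(\zeta\wt\al+\bar\zeta)}{\zeta\al_0+\bar\zeta}\cdot\frac{\zeta+\bar\zeta\be_0}{e_+(\zeta+\bar\zeta\wt\be)} .
\]
By (F2) and the reality of $g\TT$, this function is unimodular on $E$ and real on the gaps. It extends by reflection to a meromorphic function on $\C\setminus E$. Being algebraic, it has unimodular limits at the ends of the gaps. The row vector $(\zeta,\bar\zeta)g$ is a positive multiple of some $(\zeta',\bar\zeta')$. So (F3) shows that $F_\zeta$ has at most two zeros and poles in each gap, counted with multiplicity. It has no others.

By (F4), the even extension of $\log|F_\zeta|-\Im\Theta$ vanishes on $E$ and at infinity. Its Laplacian off $E$ consists of the point masses at the zeros and poles, and of the density $-2(x-x_0-2\ld(t-t_0))$ on the gaps. Hence
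\[
\big|\log|F_\zeta|-\Im\Theta\big|\le W_\zeta+W_\zeta'+\int_{\R\setminus E}(1+\tau|\ld|)\,G(\cdot,\ld)\,d\ld,
\]
where $W_\zeta$ and $W_\zeta'$ are sums as in Lemma \ref{LEM:Green}. The last term is positive and harmonic in $\C_+$. By \eqref{Green}, its value at $iN$ is $O(\Gamma(iN)+N\tau)=O(\epsilon_N)$, so it is negligible. The average of $\log|F_\zeta|$ over $\zeta$ is $\log|e_-/e_+|$. Thus $\Re(\ell_--\ell_+)$ is negligible, and the claim follows.

Let $H$ be holomorphic for $\Im z>\ka$, with $\Re H$ the Poisson integral of $|\Re\ell_+|+|\Re\ell_-|$. On the strip $|\Im z|\le\ka$, put
\[
\chi(z)=\exp\big(-H(z+2i\ka)-H^*(z-2i\ka)\big).
\]
Then $\chi^*=\chi$ and $|\chi|\le1$. On the line $\Im z=\ka$, we have $H^*(z-2i\ka)=\overline{H(z)}$, so $|\chi e^{\ell_\pm}|\le1$ there. The function $\Re H(\cdot+2i\ka)$ is negligible, since convolution with the Poisson kernel at scale $2\ka$ is bounded on $L^1(\varpi)$ and $L^2(\varpi)$. We apply \eqref{conj} to $\ell_\pm$, $H$, and $H(\cdot+2i\ka)$. This gives unimodular constants $c_\pm$ such that
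\begin{equation}\label{mult}
\|\chi e^{\ell_\pm}-c_\pm\|_{L^2(\varpi)}^2\les\epsilon_N .
\end{equation}

\smallskip\noindent
\emph{Step 3: a contour integral.}
By the definition of $e_\pm$ and the identity $(g\TT)_{12}=(g\TT)_{21}^*$, the entire function $\mathcal F=(g\TT)_{12}e^{i\Theta/2}$ satisfies
\[
\mathcal F=\begin{cases}\wt\al\,e^{\ell_-}-\al_0e^{i\Theta}e^{\ell_+}&\text{on }\Im z=\ka,\\ \wt\be^*e^{\ell_+^*}-\be_0^*e^{i\Theta}e^{\ell_-^*}&\text{on }\Im z=-\ka .\end{cases}
\]
Let $\mathcal K(z)=N(z-iN)^{-2}e^{-z^2/\Lambda^2}$. By (F4), $\mathcal F$ grows at most exponentially in the strip. So $\mathcal F\chi\mathcal K$ has the same integral over the two lines.

On both lines, $|e^{i\Theta}|\le e^{1+2|\Re z|/\Lambda}$. Hence $(1+|e^{i\Theta}|)|\mathcal K||dz|\les d\varpi$, where the lines are identified by conjugation. By Cauchy--Schwarz with \eqref{base}, \eqref{Szego}, and \eqref{mult}, replacing $\chi e^{\ell_\pm}$ by $c_\pm$ costs $O(\epsilon_N)$. Dropping the Gaussian from the terms with $\wt\al$ and $\wt\be^*$ costs $O(N/\Lambda)$. By Cauchy's formula, these two terms then give $2\pi ic_-N\wt\al'(iN)$ and $0$. We conclude that
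\begin{equation}\label{linear}
N|\wt\al'(iN)|\les\epsilon_N+\Big|\int_{\Im z=\ka}\al_0e^{i\Theta}\mathcal K\,dz\Big|+\Big|\int_{\Im z=-\ka}\be_0^*e^{i\Theta}\mathcal K\,dz\Big| .
\end{equation}

\smallskip\noindent
\emph{Step 4: dispersion.}
For $z=\ld\pm i\ka$, the function $e^{i\Theta}$ is the product of a bounded factor independent of $\ld$ and
\[
e^{i\ld(x-x_0)-i\ld^2(t-t_0)}\sum_{k\ge0}\frac{(\pm2\ka\ld(t-t_0))^k}{k!}.
\]
We have $\ka|t-t_0|\le1/\Lambda$ and $(|\ld|/\Lambda)^ke^{-\ld^2/\Lambda^2}\le\sqrt{k!}$. We may thus apply the Strichartz estimate $\|e^{it\partial_x^2}f\|_{L_t^4L_x^\infty(\R^2)}\les\|f\|_{L^2(\R)}$ term by term. It bounds the $L_t^4L_x^\infty$-norms of the two integrals in \eqref{linear}, over the arc of $x_0$, by
\[
CN^{-1/2}\big(\|\al_0\|_{L^2(\varpi)}+\|\be_0\|_{L^2(\varpi)}\big).
\]
Sum the fourth powers over the arcs using \eqref{base}, and apply H\"older's inequality in $t$. The left-hand side of \eqref{goal} is then at most
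\[
C\epsilon_N+C\tau^{-1/4}N^{-1/2}=C\epsilon_N+CN^{-1/32}\les\epsilon_N .
\]
This proves Proposition \ref{PROP:disp} and completes the proof of Theorem \ref{THM}.

\end{document}
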